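\documentclass[a4paper]{article}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\newcommand*{\Fol}{\textnormal{F\o l}}
\newcommand*{\Ad}{\operatorname{Ad}}
\newcommand*{\vol}{\operatorname{vol}}
\newcommand*{\supp}{\operatorname{supp}}
\newcommand*{\nn}{\mathfrak{n}}
\newcommand*{\RR}{\mathbb{R}}
\newcommand*{\ZZ}{\mathbb{Z}}
\newcommand*{\pr}{\mathbf{P}}

\begin{document}

\title{The F\o lner function of a polycyclic group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The purpose of this paper is to find the exact exponential rate of the
F\o lner function of a virtually polycyclic group of exponential
growth, for an arbitrary finite symmetric generating set. This function
has long been known to lie between two exponentials. We show that
$n^{-1}\log\Fol(n)$ converges, and that the limit is the value of an
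explicit isoperimetric problem in Euclidean space. The answer depends on
commutators as well as on eigenvalues: a central direction can
contribute to it without being expanded at all. The main step is a lower
bound for the size of a F\o lner set that carries a well spread random
path. As a consequence, for extensions of torsion-free nilpotent groups
by $\ZZ^d$ the general lower bound for the rate in terms of volume
growth improves by a factor of two.
\end{abstract}

\renewcommand{\thefootnote}{}
\footnotetext{2020 \emph{MSC.} Primary 20F69, 20F16. Secondary 43A07,
49Q20, 60B15.}

\section{Introduction}

The F\o lner function, which goes back to \cite{Vershik}, is the
standard quantitative measure of amenability. Let $\Gamma$ be a group
with a finite symmetric generating set $S$, and put $\partial A = \{x
\in A : xS \not\subset A\}$. Then
\[
\Fol(n) = \min\left\{ |A| : A \subset \Gamma \mbox{ finite and
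non-empty}, \ |\partial A| \le |A|/n \right\}.
\]
Suppose that $\Gamma$ has exponential growth, so the ball of radius $n$
has $\omega^{n+o(n)}$ elements with $\omega > 1$. The inequality of
Coulhon and Saloff-Coste \cite{CSC} shows that $\Fol(n)$ grows at least
exponentially. Polycyclic groups attain this smallest possible order:
\begin{equation} \label{eq:known}
e^{c_1 n} \le \Fol(n) \le e^{c_2 n} \qquad (n \mbox{ large}),
\end{equation}
with constants $0 < c_1 \le c_2$. The upper bound is due to Pittet
\cite{Pittet95, Pittet00}; see also \cite{CGP}.

The rate in (\ref{eq:known}) has a meaning of its own. Pittet and
Stankov \cite{PS} showed that the best constant in the
Coulhon--Saloff-Coste inequality for $(\Gamma, S)$ is
\begin{equation} \label{eq:CSC}
\frac{1}{\log \omega} \, \liminf_{n \to \infty} \frac{\log \Fol(n)}{n},
\end{equation}
and this number is always at least $1$. The methods behind
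(\ref{eq:known}) neither give its value nor show that the lower limit is
a limit.

Sharp results are available for some other groups. Stankov
\cite{Stankov} computed the F\o lner function of lamplighter groups with
their standard generators, and proved an exact edge isoperimetric result
for the Baumslag--Solitar group $BS(1,2)$. Sharp isoperimetry in groups
of polynomial growth, in terms of Wulff bodies, was recently studied by
Mukherjee \cite{Mukherjee}. We have not found in the literature a
determination of the rate for a polycyclic group of exponential growth.
In such a group the role of the lamps is played by digits of lattice
points. These interact through carries, and in general they do not
commute.

So let $\Gamma$ be virtually polycyclic, of exponential growth. A
subgroup of finite index maps onto some $\ZZ^d$ with nilpotent kernel,
and we think of the image of an element as its \emph{height}. We prove
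that
\begin{equation} \label{eq:main}
\lim_{n \to \infty} \frac{\log \Fol(n)}{n} = \kappa, \qquad
\kappa = \inf_{\varphi} \, V(\supp \varphi) \,
\frac{\int \tau(-\nabla \varphi)}{\int \varphi},
\end{equation}
where $\varphi \not\equiv 0$ runs over the smooth, non-negative,
compactly supported functions on $\RR^d$. The surface tension $\tau$ is
the support function of a polytope determined by $S$. The volume
exponent $V$ is read off from the Lie algebra of the nilpotent kernel.

Our \emph{basic case} is $\Gamma = \ZZ^2 \rtimes_T \ZZ$, where $T \in
SL_2(\ZZ)$ has eigenvalues $\lambda^{\pm 1}$, $\lambda > 1$. With the
usual generators, (\ref{eq:main}) gives $\Fol(n) = \lambda^{2n+o(n)}$.
If $\ZZ^2$ is replaced by the integer Heisenberg group, the answer
becomes $\lambda^{4n+o(n)}$, although the new eigenvalue is $1$.

In Section 2 we define $V$. In Section 3 we define $\tau$, construct
F\o lner sets of the size predicted by (\ref{eq:main}), and show that
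the heights of any F\o lner set have a large volume exponent. Section 4
contains the main step, which bounds the size of a set from below by the
volume exponent of a random path in it. In Section 5 this bound is used
to cut an arbitrary F\o lner set into pieces with controlled heights,
and (\ref{eq:main}) follows. The edge boundary is treated together with
the vertex boundary throughout.

\section{The volume exponent of a set of heights}

We begin with some classical facts of Mal'cev, see \cite{Segal} and
\cite{Raghunathan}. There are normal subgroups $N \subset \Gamma_1$ of
$\Gamma$ such that $\Gamma_1$ has finite index, $N$ is finitely
generated, torsion-free and nilpotent, and $\Gamma_1/N = \ZZ^d$. The
group $N$ is a cocompact lattice in a simply connected nilpotent Lie
group $L$, and its automorphisms extend uniquely to $L$. Thus one can
form a group $G = L\Gamma$, in which $L$ is normal and $L \cap \Gamma =
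N$.

Let $\nn$ be the Lie algebra of $L$, $m$ its dimension, $c$ its
nilpotency class and $\nn^{(i)}$ its lower central series. Haar measure
on $L$ is Lebesgue measure in exponential coordinates. It is invariant
under translations on both sides and under conjugation by $G$. Fix a
bounded Borel set $U \ni e$ such that the sets $\nu U$ $(\nu \in N)$
partition $L$, and normalize the measure by $\vol U = 1$.

Let $Q \ni e$ be a set of representatives of $\Gamma/\Gamma_1$. Every
$x \in G$ is uniquely $x = y \, q(x)$ with $y \in L\Gamma_1$ and $q(x)
\in Q$. The \emph{height} $s(x) \in \ZZ^d$ is the image of $y$. Notice
that
\[
s(xg) - s(x) = \sigma(q(x), g), \qquad \mbox{where } \sigma(q,g) = s(qg).
\]
By a \emph{path} we mean a sequence with $x_{t+1} \in x_t (S \cup
\{e\})$.

Below $R$ is a parameter tending to infinity. Constants denoted by $C_0$
depend only on $\Gamma$, $S$ and the choices made in this section.
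Constants denoted by $C$ may depend on other fixed quantities too, but
not on $R$. Both may change from line to line.

The group $L\Gamma_1$ acts on each $\nn^{(i)}/\nn^{(i+1)}$ through
$\ZZ^d$. The moduli of the joint eigenvalues have the form
$e^{\chi(s)}$, where $\chi$ is a linear form on $\RR^d$. These forms
are called the \emph{weights}. The first lemma is a variant of the usual
construction of a Cartan subgroup.

\begin{lem} \label{le:grading}
There are a decomposition $\nn = \bigoplus_\chi \nn_\chi$ with
$[\nn_\chi, \nn_{\chi'}] \subset \nn_{\chi+\chi'}$, and elements $a_1,
\dots, a_d \in L\Gamma_1$ whose heights are the unit vectors, with the
following properties. Each $\Ad a_i$ preserves $\nn_\chi$, and its
eigenvalues there have modulus $e^{\chi(s(a_i))}$. All commutators of
the elements $a_i^{\pm 1}$ belong to $L_0 = \exp \nn_0$.
\end{lem}

\begin{proof}
Take $g \in \Gamma_1$ such that no non-zero form $\chi$, $\chi - \chi'$
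or $\chi + \chi' - \chi''$ made of weights vanishes at $s(g)$. Let
$\nn_\chi$ be the spectral subspace of $\Ad g$ for the eigenvalues of
modulus $e^{\chi(s(g))}$, and let $\nn_\chi = 0$ if $\chi$ is not a
weight. Since $\Ad g$ is an automorphism, the choice of $g$ gives the
bracket relations. Looking at the quotients $\nn^{(i)}/\nn^{(i+1)}$, one
sees that if $y \in L\Gamma_1$ preserves $\nn_\chi$, then its
eigenvalues there have modulus $e^{\chi(s(y))}$. In particular, all
elements of the coset $L_0 g$ have the same spectral subspaces
$\nn_\chi$.

Consider $n_0 \exp(x) g$, where $n_0 \in L_0$ and $x \in \nn^{(i)}$.
Conjugation by $\exp x'$, $x' \in \nn^{(i)}$, changes $x$ by $(1 - \Ad
g) x'$ modulo $\nn^{(i+1)}$, and $1 - \Ad g$ is invertible on $\nn_\chi$
for $\chi \ne 0$. Induction on $i$ now gives two facts. Every element of
$Lg$ is conjugate under $L$ to an element of $L_0 g$. Also, an element
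of $L$ that normalizes the coset $L_0 g$ belongs to $L_0$.

By the first fact we can choose $a_i$ of the prescribed height with $a_i
g a_i^{-1} \in L_0 g$. Then $\Ad a_i$ preserves every $\nn_\chi$, so
$a_i$ normalizes $L_0$ and $L_0 g$. The second fact applies to the
commutators.
\end{proof}

Fix a basis $e_1, \dots, e_m$ of $\nn$ with $e_i \in \nn_{\chi_i}$.
Conjugation preserves volume, so $\sum_i \chi_i = 0$. Define
\[
\alpha(s) e_i = e^{\chi_i(s)} e_i, \qquad
a^s = a_1^{s_1} \cdots a_d^{s_d}, \qquad
a(x) = a^{s(x)} q(x), \qquad p(x) = x \, a(x)^{-1} \in L .
\]
The matrices $\alpha(-s(a_i)) \Ad a_i$ commute with $\alpha$ and have
eigenvalues of modulus $1$. Their powers grow polynomially, hence
\begin{equation} \label{eq:poly1}
\left\| \left(\alpha(-s) \Ad a^s\right)^{\pm 1} \right\|
\le C_0 (1+|s|)^{C_0}.
\end{equation}
Also put $z(x,g) = \log\left(g \, a(xg)^{-1} a(x)\right) \in \nn$. For
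$g$ in a fixed finite set,
\begin{equation} \label{eq:poly2}
p(x)^{-1} p(xg) = \exp\left(\Ad(a(x)) \, z(x,g)\right), \qquad
\|z(x,g)\| \le C (1+|s(x)|)^C .
\end{equation}
The equality is immediate. For the bound, sort the letters of $a^s
a^{s'}$, where $s'$ is bounded, to obtain $a^{s+s'}$. This takes
$O(1+|s|)$ transpositions. Each produces a commutator in $L_0$, which we
move to the right end by conjugating it with a product of boundedly many
powers of the $a_i$. On $\nn_0$ these conjugations have polynomial
norms. By the Baker--Campbell--Hausdorff (BCH) formula the logarithm of
the resulting element of $L_0$ has polynomial size, and
(\ref{eq:poly2}) follows.

A \emph{bracket} $w$ is an iterated Lie bracket of the vectors $e_i$,
the vectors themselves included. For $h \in \RR^m$ let $h(w)$ be the sum
of the numbers $h_i$ over all occurrences of letters $e_i$ in $w$. Put
\begin{equation} \label{eq:V}
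V(h) = \max \left\{ h(w_1) + \cdots + h(w_m) : \mbox{the brackets }
w_1, \dots, w_m \mbox{ form a basis of } \nn \right\}.
\end{equation}
The \emph{volume exponent} of a non-empty compact set $D \subset \RR^d$
is
\[
V(D) = V(h^D), \qquad h^D_i = \max_{y \in D} \chi_i(y).
\]
The function $V(h)$ is the maximum of finitely many linear forms with
non-negative coefficients. So it is increasing, Lipschitz and positively
homogeneous. The weights of any basis in (\ref{eq:V}) add up to $\sum_i
\chi_i = 0$, therefore $V(D)$ is translation invariant.

To explain the name, let $Z(h)$ be the convex hull of the vectors $\pm
e^{h(w)} w$. As for the balls of Nagel, Stein and Wainger \cite{NSW},
its volume is comparable to the largest determinant of these vectors:
\begin{equation} \label{eq:Z}
[Z(h), Z(h)] \subset Z(h), \qquad
C_0^{-1} e^{V(h)} \le \vol Z(h) \le C_0 \, e^{V(h)} .
\end{equation}

\begin{lem} \label{le:box}
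Let $K$ be fixed and $R$ large. Let $D \ni 0$ be a compact subset of the
ball of radius $KR$ about the origin. Then there is a symmetric convex
body $Z \subset \nn$ such that

(a) if $x \in \Gamma$, $s(x) \in D$, $g \in S$ and $y \in Z$, then
$\exp(y) \, p(x)^{-1} p(xg) \in \exp(y + R^{-2} Z)$;

(b) for each $u \in U$, at most $R^C e^{V(D)}$ elements $x \in \Gamma$
satisfy $s(x) \in D$ and $u^{-1} p(x) \in \exp Z$.
\end{lem}

\begin{proof}
Take $Z = Z(h)$, where $h_i = h^D_i + C_1 \log R$. By (\ref{eq:poly1})
and (\ref{eq:poly2}), if $C_1$ is large enough, then $\log(p(x)^{-1}
p(xg)) \in R^{-3} Z$. So (a) follows from the BCH formula and $[Z,Z]
\subset Z$.

Since $h^D_i \ge 0$, the set $R^{-3} Z$ also contains any fixed bounded
set. Consider the elements $x$ counted in (b) that lie in one coset of
$N$. As $p(\nu x) = \nu p(x)$ for $\nu \in N$, the sets $u^{-1} U^{-1}
p(x)$ are disjoint. They have volume $1$ and lie in $u^{-1} U^{-1} u
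\exp Z \subset \exp(2Z)$. There are $O(R^d)$ cosets to consider, so
(\ref{eq:Z}) gives (b).
\end{proof}

By (a) and induction, a path from $e$ with at most $R^2$ steps and with
heights in $D$ ends at a point with $p(x) \in \exp Z$. Hence
\begin{equation} \label{eq:count}
\mbox{such paths have at most } R^C e^{V(D)} \mbox{ different endpoints.}
\end{equation}
If all weights were zero, $\Gamma$ would have polynomial growth by
(\ref{eq:count}). So some $\chi_i$ is non-zero.

In the basic case the weights are $\pm s \log \lambda$, and $V(D) = |D|
\log \lambda$ for an interval $D$ of length $|D|$. In its Heisenberg
variant the third weight is zero. The maximum in (\ref{eq:V}) is then
attained at the basis $e_1$, $e_2$, $[e_1, e_2]$, and $V(D) = 2 |D| \log
\lambda$.

\section{The surface tension of the generating set}

For a finitely supported function $f \ge 0$ on $\Gamma$ let
\[
b(f) = \sum_{x} \left\| \left( (f(x) - f(xg))_+ \right)_{g \in S}
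\right\| , \qquad b(A) = b(\mathbf{1}_A),
\]
where $\|\cdot\|$ is either the maximum norm or the $\ell^1$ norm on
$\RR^S$. With the first choice $b(A) = |\partial A|$. With the second,
$b(A)$ is the number of edges leaving $A$. We fix one of the two, and
from now on define $\Fol(n)$ by the condition $b(A) \le |A|/n$. In both
cases
\begin{equation} \label{eq:coarea}
b(f) = \int_0^\infty b(\{f > t\}) \, dt, \qquad
|A \bigtriangleup Ag| \le C \, b(A) \quad (g \in \Gamma \mbox{ fixed}).
\end{equation}

Write $q \cdot g$ for the representative of $qg$ in $Q$. A \emph{flow}
is a function $\theta : Q \times S \to [0, \infty)$ such that, for every
$q$,
\[
\|\theta(q, \cdot)\|_* \le 1, \qquad
\sum_{g \in S} \theta(q, g) = \sum_{g \in S} \theta(q \cdot g^{-1}, g),
\]
where $\|\cdot\|_*$ is the dual norm. Its \emph{drift} is $\delta(\theta)
= |Q|^{-1} \sum_{q,g} \theta(q,g) \sigma(q,g)$. The drifts form a convex
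polytope $W \subset \RR^d$. A path from $e$ to $y \in \Gamma_1$ yields a
flow whose drift is a positive multiple of $s(y)$, so $0$ is an interior
point of $W$. The \emph{surface tension} is $\tau(\xi) = \max_{w \in W}
\xi \cdot w$. Linear programming duality gives
\begin{equation} \label{eq:dual}
\tau(\xi) = \min_{\psi : Q \to \RR} \frac{1}{|Q|} \sum_{q \in Q}
\left\| \left( (\xi \cdot \sigma(q,g) + \psi(q \cdot g) - \psi(q))_+
\right)_{g \in S} \right\| .
\end{equation}
For the vertex boundary and $\Gamma = \Gamma_1$, the polytope $W$ is
just the convex hull of $s(S)$.

Now the constant $\kappa$ in (\ref{eq:main}) is defined. The sets
constructed next are boxes of the kind used in \cite{Pittet95} and
\cite{CGP}, with their shape optimized.

\begin{thm} \label{th:upper}
We have $\limsup_{n \to \infty} n^{-1} \log \Fol(n) \le \kappa$.
\end{thm}

\begin{proof}
Take $\varphi$ as in (\ref{eq:main}), translated so that $0 \in \supp
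\varphi$. Let $D$ be the closed $\epsilon$-neighborhood of its support.
We choose $\psi_y(q)$, smooth in $y$ and vanishing for $y \notin D$, so
that the expression minimized in (\ref{eq:dual}), taken at $\xi =
-\nabla\varphi(y)$ and $\psi = \psi_y$, has integral at most $\int
\tau(-\nabla\varphi) + \epsilon$. For this it is enough to mollify a
piecewise constant choice of approximate minimizers.

Put $y(x) = s(x)/R$ and
\[
F(x) = \left( \varphi(y(x)) - R^{-1} \psi_{y(x)}(q(x)) \right)_+ .
\]
This is a function on $N \backslash \Gamma = \ZZ^d \times Q$. Denote by
$\Sigma(F)$ its sum there, and by $\bar b(F)$ the sum defining $b$,
taken over $N \backslash \Gamma$. Taylor's formula and Riemann sums give
\[
\Sigma(F) = |Q| R^d \left( \int \varphi + o(1) \right), \qquad
\bar b(F) \le |Q| R^{d-1} \left( \int \tau(-\nabla\varphi) + \epsilon
+ o(1) \right).
\]

Apply Lemma \ref{le:box} to $RD$. For $u \in U$ let $f_u(x) = F(x)$ if
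$u^{-1} p(x) \in \exp Z$, and $f_u(x) = 0$ otherwise. When $u$ runs over
$U$ and $x$ over a coset of $N$, the point $u^{-1} p(x)$ runs over $L$
exactly once. By part (a) of the lemma, right multiplication by
$p(x)^{-1} p(xg)$ moves at most a fraction $C R^{-2}$ of $\exp Z$ out of
$\exp Z$. Therefore
\[
\int_U \sum_x f_u(x) \, du = \Sigma(F) \vol Z, \qquad
\int_U b(f_u) \, du \le \left( \bar b(F) + C R^{d-2} \right) \vol Z .
\]
By (\ref{eq:coarea}) and part (b), some $f_u$ has a non-empty level set
$A$ with
\[
\frac{b(A)}{|A|} \le \frac{\beta + o(1)}{R}, \qquad
|A| \le R^C e^{R V(D)}, \qquad \mbox{where }
\beta = \frac{\int \tau(-\nabla\varphi) + \epsilon}{\int \varphi} .
\]
Take $R = (\beta + \epsilon) n$. Then let $n \to \infty$ and $\epsilon
\to 0$, and optimize over $\varphi$.
\end{proof}

Using flows in place of the functions $\psi$, one gets a converse. At
this stage it concerns only the heights of a set, and not its size.

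\begin{lem} \label{le:wulff}
Suppose that along a sequence $R \to \infty$ there are finite non-empty
sets $A = A_R$ with $b(A) \le \beta |A|/R$ and $V(s(A)) \le vR$. Then
$\beta v \ge \kappa$.
\end{lem}

\begin{proof}
Let $k$ be a smooth, even probability density supported in the ball of
radius $\epsilon$. Again put $y(x) = s(x)/R$, and let
\[
\varphi(y) = \frac{1}{|A|} \sum_{x \in A} k(y - y(x)).
\]
Then $\int \varphi = 1$ and $V(\supp \varphi) \le v + C_0 \epsilon$.
Choose flows $\theta^0_y$, measurably in $y$, with $-\nabla\varphi(y)
\cdot \delta(\theta^0_y) = \tau(-\nabla\varphi(y))$. The convolution
$\theta = k * \theta^0$ is a family of flows whose derivatives in $y$
are bounded independently of $R$. With $\mathbf{w}(y) =
\delta(\theta_y)$ we have
\begin{equation} \label{eq:div}
\int \tau(-\nabla\varphi) = \frac{1}{|A|} \sum_{x \in A}
(\operatorname{div} \mathbf{w})(y(x)).
\end{equation}

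Send the amount $\theta_{y(x)}(q(x), g)$ from $x$ to $xg$, for all $x
\in \Gamma$ and $g \in S$. The net outflow from $A$ is at most $b(A)$,
by the bound on the dual norm. By the balance condition and Taylor's
formula, the net outflow from a point $x$ equals
\[
R^{-1} \sum_{g \in S} \gamma_g(xg^{-1}) + O(R^{-2}), \qquad
\gamma_g(x) = \sigma(q(x), g) \cdot \nabla_y \theta_{y(x)}(q(x), g).
\]
Sum this over $x \in A$. The functions $\gamma_g$ are bounded, so by
(\ref{eq:coarea}) we may replace $xg^{-1}$ by $xq'$, for any $q' \in Q$,
at a total cost of $O(|A| R^{-2})$. As $q'$ runs over $Q$, so does
$q(xq')$. Hence the average of $\sum_g \gamma_g(xq')$ over $q'$ is
$(\operatorname{div} \mathbf{w})(y(x)) + O(R^{-1})$.

Comparing with (\ref{eq:div}), we get $\int \tau(-\nabla\varphi) \le
\beta + O(R^{-1})$. Thus $\kappa \le \beta (v + C_0 \epsilon)$ for every
$\epsilon > 0$.
\end{proof}

It is not true that $\log |A|$ is always about $V(s(A))$ or more. For
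instance, one may attach a long thin tentacle to a F\o lner set. The
rest of the paper shows that such parts can be cut off at a negligible
cost.

\section{Random paths in a F\o lner set}

We are going to bound $|A|$ from below by a Jacobian, after moving many
times inside $A$. This idea is that of the method of refinements of
Christ \cite{Christ} and of Tao and Wright \cite{TW}. Here the setting
is discrete and the number of moves is of order $R$, so we need an
estimate with polynomial dependence on the number of variables.

We use the Remez inequality of Brudnyi and Ganzburg \cite{BG}. If $\Pi
\subset \RR^n$ is a convex body, $E \subset \Pi$ has relative measure
$\vartheta > 0$, and $P$ is a polynomial of degree at most $r$, then
\begin{equation} \label{eq:remez}
\sup_\Pi |P| \le (4n/\vartheta)^r \sup_E |P| .
\end{equation}

\begin{lem} \label{le:image}
Let $\Pi \subset \RR^n$ be a product of symmetric intervals of length at
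least $1$, and let $E \subset \Pi$ be a Borel set of relative measure at
least $\vartheta > 0$. Let $\Phi : \RR^n \to \RR^m$ be a polynomial map
of degree at most $c$, and let $P$ be an $m \times m$ minor of its
derivative. Then for $\Lambda \ge 1$ and $x \in \Lambda \Pi$,
\[
\vol \Phi(E) \ge \frac{\vartheta}{2 c^m}
\left( \frac{\vartheta}{32 n \Lambda} \right)^{mc} |P(x)| .
\]
\end{lem}

\begin{proof}
We may assume $P(x) \ne 0$. Applying (\ref{eq:remez}) on the segment
$[-x, x]$ gives $|P(x)| \le (4\Lambda)^{mc} \sup_\Pi |P|$. Now apply it
to the part of $E$ where $|P|$ does not exceed its median. It follows
that $|P| \ge (\vartheta/(32 n \Lambda))^{mc} |P(x)|$ on a set $E'
\subset E$ of relative measure at least $\vartheta/2$ in $\Pi$.

By Fubini's theorem, the $n - m$ variables not belonging to the minor
can be fixed so that the slice of $E'$ has $m$-dimensional measure at
least $\vartheta/2$. On this slice $P$ is the Jacobian of $\Phi$ and
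does not vanish. By B\'ezout's theorem, $\Phi$ takes each value at most
$c^m$ times there. The area formula finishes the proof.
\end{proof}

\begin{thm} \label{th:path}
Fix $K \ge 1$ and $v > 0$. Along a sequence $R \to \infty$, let $A =
A_R$ be finite sets with $b(A)/|A| \to 0$ and $|s(x)| \le KR$ for $x \in
A$. Suppose that $A$ contains a random path $\zeta_0, \dots, \zeta_n$,
$n \le KR$, such that
\[
\pr(\zeta_t = x) \le \frac{K}{|A|} \quad \mbox{for all } t, x, \qquad
V(\{s(\zeta_0), \dots, s(\zeta_n)\}) \ge vR \quad \mbox{a.s.}
\]
Then $\liminf R^{-1} \log |A| \ge v$.
\end{thm}

\begin{proof}
The plan is to travel back and forth along the path, switching to a
nearby sample of it after every $\ell$ steps. The switches have almost
maximal entropy, and the endpoint is a polynomial function of them. The
constants $\epsilon$, $\ell$ and $\rho$ below are chosen in this order,
and then $R \to \infty$.

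\emph{The timetable.} Let $f_1, \dots, f_m$ generate the free nilpotent
Lie algebra of class $c$, and let $i_1, i_2, \dots$ run through $1,
\dots, m$ cyclically. The subgroups $\exp(\RR f_i)$ generate the
corresponding Lie group. So for some $M$ the map
\[
\Psi_0(r) = \log \left( \exp(r_1 f_{i_1}) \cdots \exp(r_M f_{i_M})
\right), \qquad r \in \RR^M,
\]
has an image of positive measure. By Sard's theorem it is a submersion
at some point $r^0$. Both $M$ and $r^0$ depend only on $m$ and $c$.

Fix $\epsilon > 0$. For each $i$ take the first time when
$\chi_i(s(\zeta_t))$ is maximal, and round it down to a multiple $t^i$
of $\lceil \epsilon R \rceil$. Round $\chi_i(s(\zeta_{t^i}))$ down to a
multiple $h_i$ of $\epsilon R$. The number of possible values of $(t^i,
h_i)_{i \le m}$ is bounded independently of $R$, and we condition on the
most likely one. From now on $t^i$ and $h$ are deterministic, and
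\begin{equation} \label{eq:type}
\chi_i(s(\zeta_{t^i})) \ge h_i \ \mbox{ a.s.}, \qquad
V(h) \ge (v - C_0 \epsilon) R, \qquad
\pr(\zeta_t = x) \le \frac{K'}{|A|},
\end{equation}
where $K'$ depends on $K$ and $\epsilon$.

Given a positive integer $\ell$, choose times $t_0, \dots, t_k$ in
$[0,n]$ with $|t_{j+1} - t_j| \le \ell$, which visit $t^{i_1}, \dots,
t^{i_M}$ in this order. That is, $t_{j_l} = t^{i_l}$ for some $j_1 <
\cdots < j_M < k$. For large $R$ this can be done with $k \le
2MKR/\ell$.

\emph{The switches.} Take coordinates on $\nn$ adapted to the lower
central series. Let $\Pi_\rho$ be the box in which the coordinates of
the $i$th layer are bounded by $\rho^i$. The BCH formula gives
$(\exp \Pi_\rho)^2 \subset \exp \Pi_{C_0 \rho}$ for $\rho \ge 1$. Put $B
= N \cap \exp \Pi_\rho$. For large $\rho$ the set $BU$ contains $\exp
\Pi_{\rho/C_0}$, so $|B| \ge C_0^{-1} \vol \Pi_\rho$. Since $B$ does not
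depend on $R$, (\ref{eq:coarea}) gives $|AB| \le 2|A|$ for large $R$.

We define a Markov chain $X_0, \dots, X_k$ in which $X_j$ has the law of
$\zeta_{t_j}$. Given $X_j$, let $Y = X_j \nu$, where $\nu$ is uniform on
$B$. Then draw $X_{j+1}$ from the conditional law of $\zeta_{t_{j+1}}$
given $\zeta_{t_j} \nu' = Y$, where $\nu'$ is uniform on $B$ and
independent of $\zeta$. Thus $(Y, X_{j+1})$ is distributed as
$(\zeta_{t_j} \nu', \zeta_{t_{j+1}})$. Writing $S_\ell$ for the ball of
radius $\ell$ in $\Gamma$, we have
\begin{equation} \label{eq:step}
X_j^{-1} X_{j+1} \in B B^{-1} S_\ell .
\end{equation}
For the Shannon entropy $H$, (\ref{eq:type}) gives
\begin{align*}
H(X_{j+1} \mid X_j) \ge H(X_{j+1} \mid Y)
&= H(X_{j+1}) + H(Y \mid X_{j+1}) - H(Y) \\
&\ge \log(|A|/K') + \log |B| - \log(2|A|) .
\end{align*}
Given $X_0$, the sequence of cosets $X_j N$ has at most $(C_0 \ell^d)^k$
possible values. So we can fix $X_0$ and all these cosets in such a way
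that the number $\mathcal{T}$ of trajectories of positive probability
compatible with them satisfies
\begin{equation} \label{eq:traj}
\mathcal{T} \ge \left( \frac{|B|}{C_0 K' \ell^d} \right)^k .
\end{equation}

\emph{Continuous variables.} Choose $g_j \in S_\ell$ with $X_j g_j N =
X_{j+1} N$; this choice depends only on the fixed cosets. To each of our
trajectories and each $(u_1, \dots, u_k) \in U^k$ assign the point $x =
(x_0, \dots, x_{k-1}) \in \nn^k$ defined by
\[
X_{j+1} u_{j+1} = X_j u_j \exp(x_j) \, g_j, \qquad u_0 = e .
\]
Let $E$ be the set of these points. The assignment is injective, since
$X_j u_j$ determines $X_j$ and $u_j$. It also preserves measure, because
for given $X_j u_j$ the passage from $u_{j+1}$ to $\exp x_j$ consists of
a conjugation and a translation. Hence $\vol E = \mathcal{T}$.

By (\ref{eq:step}), $\exp x_j \in U^{-1} B B^{-1} U_\ell$, where $U_\ell
\subset L$ is a bounded set depending only on $\ell$. If $\rho$ is large
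enough, it follows that $x_j \in \Pi$, where $\Pi = \Pi_{C_0 \rho}$ and
$\vol \Pi \le C_0 |B|$. By (\ref{eq:traj}) and the bound on $k$, the
relative measure of $E$ in $\Pi^k$ is at least
\begin{equation} \label{eq:rel}
(C_0 K' \ell^d)^{-2MKR/\ell} \ge e^{-\epsilon R},
\end{equation}
provided that $\ell$ was chosen large enough.

The elements $\bar a_j = a(X_j)$ and $z_j = z(X_j, g_j)$ depend only on
the fixed cosets, and $g_j = \exp(z_j) \bar a_j^{-1} \bar a_{j+1}$.
Therefore
\[
X_k u_k = p(X_0) \exp(\Phi(x)) \, \bar a_k, \qquad
\Phi(x) = \log \prod_{j=0}^{k-1} \bar a_j \exp(x_j) \exp(z_j) \,
\bar a_j^{-1} .
\]
The map $\Phi$ is polynomial, of degree at most $c$. Since $X_k u_k \in
AU$,
\begin{equation} \label{eq:small}
\vol \Phi(E) \le |A| .
\end{equation}

\emph{A large Jacobian.} For $r \in \RR^M$ define $x(r) \in \nn^k$ by
\[
\exp(x_j(r)) \exp(z_j) = \left\{
\begin{array}{ll}
\exp\left( r_l \, e^{h_{i_l}} \Ad(\bar a_j)^{-1} e_{i_l} \right)
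 & \mbox{if } j = j_l, \\
e & \mbox{if } j \notin \{j_1, \dots, j_M\}.
\end{array} \right.
\]
By (\ref{eq:poly1}), (\ref{eq:poly2}) and the first inequality in
(\ref{eq:type}), both $x(r^0)$ and the derivative of $x(r)$ at $r^0$
have norm at most $R^C$.

We have $\Phi(x(r)) = \pi(\Psi_0(r))$, where $\pi$ is the Lie algebra
homomorphism with $\pi(f_i) = e^{h_i} e_i$. The derivative of $\Psi_0$
at $r^0$ maps the unit ball onto a fixed convex neighborhood of $0$. The
image of this neighborhood under $\pi$ contains $C_0^{-1} Z(h)$. By
(\ref{eq:Z}), the derivative of $\pi \circ \Psi_0$ at $r^0$ has an $m
\times m$ minor of size at least $C_0^{-1} e^{V(h)}$. The derivative of
$\Phi$ has at most $(mk)^m$ such minors. So by the chain rule and the
Cauchy--Binet formula, one of them, say $P$, satisfies
\[
|P(x(r^0))| \ge R^{-C} e^{V(h)} .
\]

Apply Lemma \ref{le:image} to $E \subset \Pi^k$, with $\Lambda = R^C$.
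By (\ref{eq:rel}), (\ref{eq:small}) and (\ref{eq:type}),
\[
|A| \ge R^{-C} e^{V(h) - (mc+1) \epsilon R}
\ge R^{-C} e^{(v - C_0 \epsilon) R} .
\]
As $\epsilon$ was arbitrary, the theorem is proved.
\end{proof}

\section{The asymptotics of the F\o lner function}

In the next two lemmas $K$ and $v$ are fixed, and $A = A_R$ is a
sequence of finite non-empty sets such that
\begin{equation} \label{eq:hyp}
\frac{b(A)}{|A|} \to 0, \qquad \max_{x \in A} |s(x)| \le KR, \qquad
\limsup \frac{\log |A|}{R} < v .
\end{equation}
Call a path in $A$ \emph{wide} if the volume exponent of its set of
heights is at least $vR$. By Theorem \ref{th:path}, wide paths cannot be
spread evenly over $A$. The usual duality between packing paths and
blocking them turns this into the following statement.

\begin{lem} \label{le:toll}
For every $\eta > 0$ and all large $R$ there is a function $\rho : A \to
[0, \infty)$ with $\sum_{x \in A} \rho(x) \le \eta |A|$, such that
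$\sum_t \rho(x_t) \ge R$ for every wide path $(x_t)$.
\end{lem}

\begin{proof}
Put $n = \lceil 2R/\eta \rceil$, and let $K_1$ be a large constant.
Consider the finite family of closed wide paths of period at most $2n$.
Each has an occupation measure, normalized to be a probability measure
on $A$. Suppose that some mixture of these measures is bounded by
$K_1/|A|$. Choose a closed path according to this mixture and follow it
for $2n$ steps from a uniformly chosen time. The resulting random path
satisfies the conditions of Theorem \ref{th:path}, with a larger $K$. By
(\ref{eq:hyp}), this is impossible for large $R$.

So by the minimax theorem there is a probability vector $\mu$ on $A$
whose average along every path of the family is at least $K_1/|A|$. (If
the family is empty, take any $\mu$.) Let
\[
\rho(x) = \frac{\eta}{2} \left( 1 + |A| \mu(x) \right).
\]
Take a wide path $x_0, \dots, x_r$. If $r \ge n$, the constant term
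already gives $\sum_t \rho(x_t) \ge R$. If $r < n$, going forth and back
produces a member of the family, whence $\sum_t |A| \mu(x_t) \ge K_1 r$.
Moreover $r \ge vR/C_0$, because the path is wide. It is enough to take
$K_1 \ge 2C_0/(\eta v)$.
\end{proof}

\begin{lem} \label{le:cut}
For every $\epsilon > 0$ and all large $R$, the set $A$ has a partition
into sets $A'$ such that
\[
V(s(A')) \le (v + C_0 \epsilon) R \quad \mbox{for each } A', \qquad
\sum_{A'} b(A') \le b(A) + \epsilon |A|/R .
\]
\end{lem}

\begin{proof}
Take $\rho$ from Lemma \ref{le:toll}. Give the length $\rho(x) +
\rho(xg)$ to each edge $(x, xg)$ inside $A$, and let
$\operatorname{dist}$ be the resulting path distance, which may be
infinite. Let $K_2 > 0$ be a constant such that each $\chi_i \circ s$
oscillates by at most $K_2 R$ on $A$. Put $\Lambda = (2m+1) K_2$ and
\[
h_i(x) = \max_{x' \in A} \left( \chi_i(s(x')) - \Lambda
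\operatorname{dist}(x, x') \right) \ge \chi_i(s(x)), \qquad
1 \le i \le m .
\]
A maximizer $x'_i$ is at distance at most $R/(2m+1)$ from $x$. So there
is a path which visits $x'_1, \dots, x'_m$, returning to $x$ after each,
and has total length less than $R$. This path is not wide. Since $h_i(x)
\le \chi_i(s(x'_i))$ and $V$ is increasing,
\begin{equation} \label{eq:label}
V(h(x)) < vR \qquad (x \in A).
\end{equation}

Cover $\RR^m$ by a grid of cubes of side $\epsilon R$, shifted uniformly
at random. Partition $A$ according to the cube that contains $h(x)$. If
$x$ and $x'$ are in the same piece, then $\chi_i(s(x')) \le h_i(x) +
\epsilon R$. Together with (\ref{eq:label}) this gives the first
assertion.

Each $h_i$ is $\Lambda$-Lipschitz for $\operatorname{dist}$. So an edge
$(x, xg)$ inside $A$ is cut with probability at most $m \Lambda (\rho(x)
+ \rho(xg))/(\epsilon R)$. The expected number of directed edges cut is
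at most $2 m \Lambda |S| \eta |A|/(\epsilon R)$. Each of them adds at
most $1$ to $\sum b(A')$. If $\eta$ is small enough, some shift of the
grid satisfies the second assertion.
\end{proof}

We can now prove (\ref{eq:main}), together with simple bounds for its
constant.

\begin{thm} \label{th:main}
Let $\Gamma$ be a virtually polycyclic group of exponential growth, and
let $S$ be any finite symmetric generating set. For either the vertex or
the edge boundary, let $V$, $W$ and $\tau$ be as in Sections 2 and 3,
and let $\kappa$ be the infimum in (\ref{eq:main}). Then

(a) $\Fol(n) = e^{(\kappa + o(1)) n}$ as $n \to \infty$;

(b) $0 < V(W) \le \kappa \le d \, V(W)$, and in particular $\kappa =
V(W)$ if $d = 1$;

(c) for the vertex boundary, if $\Gamma = \Gamma_1$, then $\kappa \ge 2
\log \omega$, so the constant (\ref{eq:CSC}) is at least $2$.
\end{thm}

\begin{proof}
In view of Theorem \ref{th:upper}, for (a) it is enough to show that $v
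\ge \kappa$ whenever $v > \liminf n^{-1} \log \Fol(n)$. Along a sequence
$R \to \infty$ there are sets $A$ with $b(A) \le |A|/R$ and $\limsup
R^{-1} \log |A| < v$.

Fix $\epsilon > 0$. Partition $A$ by its heights, using a randomly
shifted grid in $\RR^d$ of side $C_0 R/\epsilon$. On average at most
$\epsilon |A|/R$ directed edges are cut. So for some shift one of the
pieces has boundary-to-size ratio at most $(1+\epsilon)/R$. After a left
translation by an element of $\Gamma_1$, this piece satisfies
(\ref{eq:hyp}). By Lemma \ref{le:cut} it has a non-empty subset $A'$
with
\[
\frac{b(A')}{|A'|} \le \frac{1 + 2\epsilon}{R}, \qquad
V(s(A')) \le (v + C_0 \epsilon) R .
\]
Lemma \ref{le:wulff} gives $(1 + 2\epsilon)(v + C_0 \epsilon) \ge
\kappa$. Letting $\epsilon \to 0$ proves (a).

Next, $V(W) \ge \sum_i \tau(\chi_i) > 0$, since some weight is non-zero.
Let $\mathbf{n}$ be the outer normal of $W$. Then $\int_{\partial W}
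\tau(\mathbf{n}) = d \vol W$, so mollifications of $\mathbf{1}_W$ show
that $\kappa \le d \, V(W)$.

For the lower bound in (b) take any $\varphi$, and put $h = h^{\supp
\varphi}$ and $r = V(h)/V(W)$. For the indices with $\chi_i \ne 0$ let
\[
r_i(y) = \frac{h_i - \chi_i(y)}{\tau(\chi_i)},
\]
and choose $w_i \in W$ with $\chi_i(w_i) = \tau(\chi_i)$. Let $D_i$ be
the set of points $y$ for which $i$ is the first index minimizing
$r_i(y)$. In the direction $w_i$ the function $r_i$ decreases at rate
$1$ and the others at rate at most $1$. So $D_i + t w_i \subset D_i$ for
$t \ge 0$.

If $y \in D_i \cap \supp \varphi$, then $\chi_j \le h_j$ on $y + r_i(y)
W$ for all $j$, which implies $r_i(y) \le r$. Thus $\varphi(y + r w_i) =
0$, and
\[
\varphi(y) \le \int_0^r \tau(-\nabla\varphi(y + t w_i)) \, dt .
\]
Integrating over $D_i$ and summing over $i$, we get $\int \varphi \le r
\int \tau(-\nabla\varphi)$. This proves (b).

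Finally, in the situation of (c), $W$ is the convex hull of $s(S)$ and
is symmetric. The heights of a path with $2n$ steps lie in $y + nW$,
where $y$ is the height of its midpoint. For paths from $e$ there are
$O(n^d)$ possible values of $y$. By (\ref{eq:count}), the ball of radius
$2n$ has at most $n^C e^{n V(W)}$ elements. Hence $2 \log \omega \le
V(W) \le \kappa$.
\end{proof}

Part (a) can also be read as an isoperimetric inequality with the best
possible constant:
\[
b(A) \ge (\kappa - o(1)) \frac{|A|}{\log |A|} \qquad (|A| \to \infty).
\]

Let us return to the basic case, now with an arbitrary generating set.
Here $W = [-w, w]$, where $w = \max_{g \in S} s(g)$ for the vertex
boundary and $w = \sum_{g \in S} s(g)_+$ for the edge boundary. By (a)
and (b), $\Fol(n) = \lambda^{2wn + o(n)}$. In the Heisenberg variant
$\Fol(n) = \lambda^{4wn + o(n)}$. The usual generators have $w = 1$,
which gives the values stated in the introduction.

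Our argument does not determine the order of the error term $o(n)$, nor
the exact minimizers for a given $n$.

\end{document}
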